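# Quantum modularity and resurgence for all knots and integer homology spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kashaev invariant of every knot, and the Witten–Reshetikhin–Turaev (WRT) invariant of every integer homology sphere, is a coordinate of a vector-valued quantum modular form whose cocycle is meromorphic on cut planes. We show that the Kashaev invariant of every knot, and the WRT invariant of every closed 3-manifold, satisfies a linear recursion in the level $N$ with coefficients holomorphic at $N=\infty$. We deduce that the Ohtsuki series, and the Melvin–Morton–Rozansky series at any fixed complex colour, are always resurgent and Borel summable. This gives a canonical analytic interpolation of the coloured Jones polynomials of every knot near $q=1$.

## 1. Introduction

Write $e(x)=e^{2\pi\mathrm ix}$ and $(y;q)_k=\prod_{j=0}^{k-1}(1-yq^j)$. Let $J_{K,n}(q)$ be the coloured Jones polynomial of a knot $K$, normalised to be $1$ on the unknot. The Kashaev invariant at a root of unity $q$ of order $N$ is $J_{K,N}(q)$. Habiro's polynomials $H_n\in\mathbb Z[q^{\pm1}]$ give a formal interpolation in the colour:
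$$\Phi_K(\lambda,h)=\sum_{n\ge0}H_n(q)\prod_{j=1}^n(q^\lambda+q^{-\lambda}-q^j-q^{-j})\in\mathbb Q[\lambda][[h]],\qquad q=e^{-h}.\tag{1}$$
This is the Melvin–Morton–Rozansky series, expanded at fixed colour $\lambda$. At $\lambda=0$ it is the Taylor series of the Kashaev invariant. Its analogue for an integer homology sphere $M$ is the Ohtsuki series $\Phi_M(h)$.

Kashaev, Mangazeev and Mariño [KMM] turn such series into analytic functions in examples. They ask whether this can be done for all knots, and for 3-manifolds independently of a surgery presentation. Two older conjectures lie behind these questions: the resurgence conjecture of Garoufalidis [G], and the quantum modularity conjecture of Zagier and Garoufalidis–Zagier [Z, GZ].

### Previous results

* For all knots and integer homology spheres, the Borel transforms converge near the origin (Garoufalidis–Lê [GL1]).
* Resurgence was known in families with one-dimensional formulas. These include the trefoil [CG], Seifert homology spheres [AM], and sum-product series such as that of $4_1$ [ES]. Fantini–Wheeler [FW] proved summability at the nontrivial connections of $4_1$ and $5_2$. See [GGMW] for conjectures at the trivial connection.
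* Quantum modular cocycles were known for one-dimensional state integrals, a handful of hyperbolic knots and one closed hyperbolic manifold [GZ, GW, W]; see the November 2026 account in [GRW, §1.1]. Related results cover asymptotic modularity for small knots [BD] and negative definite plumbings [Mu]. Garoufalidis–Wheeler [GW] expect modularity for all proper $q$-hypergeometric modules.
* Fang [Fang] proved that the $q$-Borel transform of [KMM] is meromorphic for every knot of positive critical level. He obtained the sums under further hypotheses, satisfied by a family of twist knots.

### New results

**Theorem A (quantum modularity).** *Let $Z(\omega)$ be the Kashaev invariant of a knot, or the WRT invariant of an integer homology sphere, at $q=e(\omega)$. There is a function $\mathbf J:\mathbb Q/\mathbb Z\to\mathbb C^r$ with first coordinate $Z$ and the following property. For each $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb Z)$ there is an invertible matrix $\Omega_\gamma$ of functions meromorphic near $\mathbb R\setminus\{\gamma^{-1}\infty\}$ such that*
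$$\mathbf J(\gamma\omega)=\Omega_\gamma(\omega)\,\mathbf J(\omega)$$
*for all rational $\omega$ outside a closed discrete subset of $\mathbb R\setminus\{\gamma^{-1}\infty\}$. The $\Omega_\gamma$ form a cocycle. For $c\ne0$, the restriction of $\Omega_\gamma$ to $c\omega+d>0$ extends meromorphically to the cut plane $c\omega+d\notin(-\infty,0]$.*

**Theorem B (recursion in the level).** *Let $Z_N$ be the Kashaev invariant of a knot, or the $SU(2)$ WRT invariant of any closed oriented 3-manifold, at $q=e(1/N)$. There are functions $a_0,\dots,a_m$ holomorphic at $0$, with $a_0(0)a_m(0)\neq0$, such that*
$$\sum_{j=0}^m a_j(1/N)\,Z_{N+j}=0\qquad\text{for all large }N.$$
*The series $\sum Z_Nz^N$ continues analytically along every path in the complement of a finite subset of $\mathbb C$.*

For $\Phi=1+\sum_{n\geq1}\phi_nh^n$, put $\widehat\Phi(\xi)=\sum_{n\ge1}\phi_n\xi^{n-1}/(n-1)!$.

**Theorem C (resurgence and summability).** *Let $\Phi$ be $\Phi_K(\lambda,\cdot)$ or $\Phi_M$. There is a finite union $\Sigma$ of cosets of $4\pi^2\mathbb Z$, independent of $\lambda\in\mathbb C$, such that $\widehat\Phi$ continues analytically along every path in $\mathbb C\setminus\Sigma$ from a fixed base point near $0$. The continuation is entire in $\lambda$. Along paths of length $\ell$ that stay at distance at least $\eta$ from $\Sigma$,*
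$$|\widehat\Phi|\le Ce^{C\ell},$$
*where $C$ depends only on the knot or manifold, on $\eta$, and on a bound for $|\lambda|$.*

Thus $\Phi$ is Borel summable along every ray that misses $\Sigma\setminus\{0\}$, and laterally summable along every ray. Let $s_\pm\Phi$ be the lateral sums along $\mathbb R_{>0}$. They depend only on $\Phi$, so they are topological invariants.

**Corollary D (analytic invariants).** *For every knot $K$ and every $R_0>0$ there is $C$ such that $s_\pm\Phi_K$ is holomorphic on $|\lambda|<R_0$, $\operatorname{Re}(1/h)>C$. It equals $J_{K,n}(e^{-h})$ at positive integers $\lambda=n$. It is asymptotic to $\Phi_K$ as $h\to0^+$, uniformly in $\lambda$. It satisfies every linear recursion of $J_{K,n}$ with coefficients in $\mathbb Q[q^{\pm1},q^{\pm n}]$. Likewise, $s_\pm\Phi_M$ is a holomorphic invariant of $M$ asymptotic to the Ohtsuki series.*

**What is not proved.** Theorems B and C prove the analytic continuation conjectured in [G]. We do not identify the singularities with Chern–Simons values, and we do not prove the conjectured quasi-unipotence or arithmetic of the monodromy. In particular, we do not prove the volume conjecture or the asymptotic form of Zagier's conjecture. In Theorem A the cocycle may have poles, and the auxiliary coordinates depend on a presentation. Corollary D uses ordinary Borel summation at fixed colour, not the deformed summation of [KMM].

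**Method.** Sums at $q=e(\omega)$ and at $\tilde q=e(-1/\omega)$ are linear functionals on two finite-dimensional spaces. A double complex gives a canonical map between these spaces. We show that this map is holomorphic for nonreal $\omega$ and continuous at real $\omega$, so it is holomorphic across the real axis. No saddle point analysis or nondegeneracy assumption is needed. Taking $\omega=1+1/N$ relates level $N$ to level $N+1$.

We borrow the two commuting shifts from Faddeev [Fa] and their use at rational points from Garoufalidis–Kashaev [GK]. The compactness argument in §3 follows Bieri–Strebel [BS], and the extension to the cut plane follows Lewis–Zagier [LZ]. The Borel-plane treatment of difference equations is Écalle's.

## 2. State sums

A *datum* consists of a symmetric integer $d\times d$ matrix $B$ with even diagonal, signs $\sigma_i\in\{0,\pm1\}$, and integers $n_i$. Put $Q(k)=\frac12k^TBk$ and
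$$p_i(z)=1-(X^{n_i}z)^{\sigma_i}\quad(\sigma_i\ne0),\qquad p_i(z)=1\quad(\sigma_i=0),$$
where $X\in\mathbb C^\times$ is a parameter. Let $q$ be a root of unity of order $N$, and let $[k]\in\{0,\dots,N-1\}$ denote the residue of $k$. For a Laurent polynomial $f(z_1,\dots,z_d)$, set
$$t(k)=q^{Q(k)}\prod_{i=1}^d\prod_{j=1}^{[k_i]}p_i(q^j),\qquad Z[f]=\sum_{k\in(\mathbb Z/N)^d}f(q^{k_1},\dots,q^{k_d})\,t(k).$$
A *state sum* is a linear combination of such sums, for finitely many data, with coefficients in $\mathbb C(q)[X^{\pm1},N^{\pm1}]$. We ignore values at finitely many roots of unity. When $X$ does not occur, we omit it everywhere below.

**Lemma 1.** *Let $P_N\subset\mathbb Z^m\cap[-CN,CN]^m$ be cut out by finitely many integer affine inequalities in $(k,N)$. Let $L$ and $\ell_1,\dots,\ell_s$ be integer affine forms in $(k,N)$, with $0\le\ell_j<N$ on $P_N$. Let $G\in\mathbb Q[k,N]$ have degree at most $2$. Let each $F_j(\ell)$ be $(q;q)_\ell^{\pm1}$ or $(qX^{\pm1};q)_\ell$. Then, for each $c\in\mathbb Q$, the terms with $G\equiv c\pmod1$ in*
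$$\sum_{k\in P_N}(-1)^Lq^G\prod_jF_j(\ell_j)\tag{2}$$
*add up to $q^c$ times a state sum.*

*Proof.* Introduce an extra summation variable constrained to equal $N$, and use it in place of $N$ in $L$ and $G$. Split all variables into residue classes modulo an even common denominator of the coefficients of $G$. This reduces us to $L=0$ and $G\in\mathbb Z[k]$.

Let $\mathcal S$ be the span, over the coefficient ring above, of the functions of $k\in(\mathbb Z/N)^m$ of the form
$$\sum_{k'\bmod N}q^{G'(k,k')}\prod_i\prod_{j=1}^{[k_i']}p_i(q^j),$$
with $G'$ an integer polynomial of degree at most $2$. The class $\mathcal S$ is closed under products, integer affine substitutions and summation over a variable. Summing over all variables gives a state sum.

Inserting $N^{-1}\sum_lq^{l(k'-k)}$ shows that $\mathcal S$ contains $(q;q)_{[k]}$, $(q^{-1};q^{-1})_{[k]}$ and $(qX^{\pm1};q)_{[k]}$. Since $(q;q)_{N-1}=N$, it also contains
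$$\frac1{(q;q)_{[k]}}=\frac{(q^{-1};q^{-1})_{[-1-k]}}N,\qquad [k]=\sum_{l\bmod N}q^{(k+1)l}\frac{(q;q)_{[l-1]}}{(q;q)_{[l]}}-\frac{N+1}2 .$$
The second identity is the finite Fourier expansion of $[k]$.

Write the points of $P_N$ as $[k]+Nv$, with $v$ in a fixed finite set. For fixed $v$ and an integer affine form $\ell$, the function $\lfloor\ell/N\rfloor=(\ell-[\ell])/N$ lies in $\mathcal S$. Its values lie in a finite set independent of $N$. So the indicator of $\ell\ge0$ is a fixed polynomial in it, and lies in $\mathcal S$. ∎

We use three known formulas. Put $\{n\}=q^{n/2}-q^{-n/2}$ and $\{n\}!=\{1\}\cdots\{n\}$.

**(a)** The $R$-matrix formula [KM, GL2] writes the coloured Jones polynomial of a framed link, and also the normalised $J_{K,n}$, as a sum of the shape (2). The colours take the place of $N$, and every $\ell_j$ is smaller than the largest colour. The WRT invariant at $q=e(1/N)$ is a sum over colours less than $N$, weighted by quantum dimensions. It is normalised by fixed powers of $\sqrt{2/N}\sin(\pi/N)$ and $e(3(N-2)/8N)$.

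**(b)** By [H, Lemma 6.1], in the form given in [GL2],
$$H_n=\sum_{k=1}^{n+1}\frac{(-1)^{n+1-k}\{2k\}\{k\}}{\{n+1-k\}!\,\{n+1+k\}!}\,J_{K,k}.$$
With $X=q^\lambda$, the product in (1) equals $(-1)^nq^{-n(n+1)/2}(qX;q)_n(q/X;q)_n$.

**(c)** Let an integer homology sphere $M$ be obtained by surgery, with framings $f_i=\pm1$, on an algebraically split link $L$. Let $J_L$ be the zero-framed invariant and $V_j$ the representation of dimension $j+1$. Habiro's invariant [H] is
$$J_M=\sum_{k_i\ge0}J_L(P'_{k_1},P'_{k_2},\dots)\prod_i(-f_i)^{k_i}q^{-f_ik_i(k_i+3)/4},$$
$$P'_k=\frac{V_k}{\{k\}!}+\sum_{j<k}\frac{(-1)^{k-j}\{2j+2\}\{2k+1\}!}{\{k\}!\,\{k-j\}!\,\{k+j+2\}!}V_j .$$
A term with $\max k_i=n$ lies in $\frac{(q^{n+1};q)_{n+1}}{1-q}\mathbb Z[q^{\pm1}]$. The values of $J_M$ at roots of unity are the WRT invariants, and its expansion at $q=1$ is $\Phi_M$.

At order $N>1$, only terms with $2n+1<N$ contribute to (c). If a sum (2) lies in $\mathbb Z[q^{\pm1}]$ for indeterminate $q$, its terms with $G\notin\mathbb Z$ cancel. Hence both invariants in Theorem A are state sums.

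## 3. Finite generation with binomial denominators

Fix a datum. Let $R=\mathbb Z[q^{\pm1},X^{\pm1}]$ and $\mathcal A=R[z_1^{\pm1},\dots,z_d^{\pm1}]$. Let $\mathbf e_i$ be the standard basis vectors and $|\cdot|$ the Euclidean norm. Define commuting operators and an $R$-submodule by
$$T_if=r_i(z)f(z_1,\dots,qz_i,\dots,z_d),\qquad r_i=q^{B_{ii}/2}z^{B\mathbf e_i}p_i(qz_i),$$
$$\mathcal N=\sum_i(T_i-1)\big((1-z_i)\mathcal A\big).$$
We have $t(k+\mathbf e_i)=r_i(q^k)t(k)$ unless $k_i\equiv-1$. In that case $1-qz_i$ vanishes at $z=q^k$. Therefore $Z[f]=0$ for $f\in\mathcal N$.

**Lemma 2.** *There are $A,C,\eta>0$ with the following property. For each $a\in\mathbb Z^d$ with $|a|>A$ there is $\Delta_a\in R$ such that:*

* *$\Delta_a$ is a product of at most $C$ factors $1\pm q^jX^l$, with $\eta|a|\le j\le C|a|$ and $|l|\le C$;*
* *modulo $\mathcal N$, the element $\Delta_az^a$ is a sum of at most $C$ terms $\pm q^jX^lz^{a'}$, with $|a'|\le|a|-\eta$, $|j|\le C|a|$ and $|l|\le C$.*

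*Proof.* Adjoin invertible indeterminates $w_i$ to $R$, and replace $T_i$ by $w_iT_i$. Call the resulting objects $R'$, $\mathcal A'$ and $\mathcal N'$. If $F\in\mathcal N'$, then $z^aF|_{w=q^a}\in\mathcal N$.

Fix a unit vector $\nu\in\mathbb R^d$ and give $z^b$ the weight $\nu\cdot b$. Let $\mathcal G$ be the span of the top-weight parts of elements of $\mathcal N'$.

*Claim.* For some $\nu'\in\mathbb Z^d$ with $\nu\cdot\nu'>0$, the module $\mathcal G$ contains a product $\Delta$, possibly empty, of factors $1\pm q^jX^lw^{\nu'}$.

Let $\rho_i$ be the top weight of $r_i$, and put $I=\{i:\nu_i\ne0\}$. For $i\in I$, the top parts of $1-z_i$ and of $r_i$ are units. The latter is a multiple of $z^{B\mathbf e_i+s_i\mathbf e_i}$ with $s_i\in\{0,\sigma_i\}$. If $\rho_i\ne0$ for some $i\in I$, then the top part of $(w_iT_i-1)((1-z_i)z^b)$ is a unit monomial. A suitable choice of $b$ gives $1\in\mathcal G$, and the claim holds.

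So assume $\rho_i=(B\nu)_i+s_i\nu_i=0$ for all $i\in I$. The top part $T_i^0$ of $w_iT_i$ is then invertible, and $(T_i^0-1)\mathcal A'\subset\mathcal G$.

Let $I'=\{i\notin I:(B\nu)_i\ne0\}$. For $i\in I'$, the module $\mathcal G$ contains $(1-z_i)\mathcal A'$ or $p_i(qz_i)(1-qz_i)\mathcal A'$, according to the sign of $\rho_i=(B\nu)_i$. In both cases it contains the ideal generated by
$$\pi_i=(1-z_i)(1-qz_i)(1-qX^{n_i}z_i).$$

Choose an integer vector $\nu'$ with $\nu\cdot\nu'>0$ in the smallest rational subspace containing $\nu$. It satisfies every rational linear equation that $\nu$ satisfies. Put $T^0=\prod_{i\in I}(T_i^0)^{\nu'_i}$, so that $(T^0-1)\mathcal A'\subset\mathcal G$. The operator $T^0$ rescales the variables $z_i$ with $i\in I$, and then multiplies by $\kappa w^{\nu'}z^b$. Here $\kappa=\pm q^jX^l$ and $b=B\nu'+\sum_{i\in I}s_i\nu_i'\mathbf e_i$. By the choice of $\nu'$, the vector $b$ is supported on $I'$.

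It follows that $\mathcal G$ contains the ideal of $R'[z_i^{\pm1}:i\in I']$ generated by $1-\kappa w^{\nu'}z^b$ and the $\pi_i$. The quotient of this ring by the $\pi_i$ is free of finite rank over $R'$. So the ideal contains the determinant of multiplication by $1-\kappa w^{\nu'}z^b$ on that quotient. This determinant is the product of its values at the roots of the $\pi_i$. The claim follows.

Thus $\mathcal N'$ contains $\Delta$ plus finitely many terms whose exponents $b$ satisfy $\nu\cdot b<0$. Suppose $|a|$ is large and $a/|a|$ is close to $\nu$. Then $|a+b|\le|a|-\eta$ for these $b$, and $\nu'\cdot a\ge2\eta|a|$, for some $\eta>0$. Cover the unit sphere by finitely many such neighbourhoods and substitute $w=q^a$. ∎

By Lemma 2, the space $\mathcal H=(\mathcal A/\mathcal N)\otimes\operatorname{Frac}R$ is finite-dimensional. Choose a basis of monomials $f_1,\dots,f_r$, and let $\mu(f)$ be the row vector of coordinates of $f$. For each $A'\ge A$ there is a nonzero $D\in R$ such that
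$$D\mu(z^a)\in R^r,\qquad Dz^a-\sum_jD\mu_j(z^a)f_j\in\mathcal N\qquad(|a|\le A').\tag{3}$$

Enlarge $A$ so that $j\ge|l|+1$ in every factor of $\Delta_a$. Put $q=e(\omega)$ and $X=e(u)$, with $|\operatorname{Im}u|<|\operatorname{Im}\omega|$. Each factor then has modulus at least $1-e^{-2\pi|\operatorname{Im}\omega|}$. Applying Lemma 2 at most $|a|/\eta$ times shows that $D\mu(z^a)$ is holomorphic on this region, and that
$$|D\mu(z^a)|\le c_1\big(2+|\operatorname{Im}\omega|^{-1}\big)^{C_1|a|}\,e^{C_1|\operatorname{Im}\omega|\,|a|^2}.\tag{4}$$
Here $C_1$ depends only on the datum, and $c_1$ is bounded on bounded sets of $(\omega,u)$.

## 4. A double complex

Let $\operatorname{Re}\omega>0$ and let $u$ be small. Put
$$q=e(\omega),\quad X=e(u),\quad z_i=e(x_i),\qquad\tilde q=e(-1/\omega),\quad\tilde X=e(u/\omega),\quad\tilde z_i=e(x_i/\omega).$$
A tilde on any object means that it is formed with the second set of variables. On functions of $x\in\mathbb C^d$, define commuting operators
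$$S_iF(x)=F(x+\mathbf e_i),\qquad T_iF(x)=r_i(z)F(x+\omega\mathbf e_i).$$

### The intertwiner

For $\sigma=\pm1$ and $-\operatorname{Re}\omega<\operatorname{Re}x<1$, Faddeev's quantum dilogarithm is
$$E_\sigma(x)=\exp\int_{\mathbb R+\mathrm i\sigma0}\frac{e^{(x+\omega)s}}{(e^s-1)(e^{\omega s}-1)}\frac{ds}s .$$
Summing residues gives
$$E_\sigma(x+\omega)=\frac{E_\sigma(x)}{1-e(x+\omega)^\sigma},\qquad E_\sigma(x+1)=\frac{E_\sigma(x)}{1-e(x/\omega)^\sigma}.$$
On closed substrips the integral is bounded for $\sigma\operatorname{Im}x\ge0$. For $\sigma\operatorname{Im}x\le0$, moving the contour across $0$ shows that it equals $-\sigma\pi\mathrm ix^2/\omega+O(1+|x|)$.

Define
$$\mathcal E(x)=e(-Q(x)/\omega)\prod_{\sigma_i\ne0}\frac{E_{\sigma_i}(x_i+n_iu)}{E_{\sigma_i}(n_iu)}.$$
Then
$$\mathcal E(0)=1,\qquad T_i\mathcal E=\mathcal E,\qquad S_i^{-1}\mathcal E=\tilde r_i(\tilde z)\,\mathcal E.\tag{5}$$
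Write $y=\operatorname{Im}x$. On products of closed substrips, $\mathcal E$ satisfies a bound
$$|F(x)|\le c_0\,e^{b|y|+\epsilon|y|^2}\tag{6}$$
with $\epsilon=\epsilon(\omega):=C_0|\operatorname{Im}(1/\omega)|$. Here $C_0>0$ depends only on $B$, and $c_0,b$ are locally uniform in $(\omega,u)$.

### The complex

Fix an open interval $U$ with closure in $(-\operatorname{Re}\omega,\,1-\operatorname{Re}\omega)$, and fix $\epsilon\ge\epsilon(\omega)$. For $I,J\subset[d]=\{1,\dots,d\}$, put
$$L_i=\mathbf 1_{i\notin I}+\operatorname{Re}\omega\cdot\mathbf 1_{i\notin J}.$$
Let $C^{I,J}$ be the space of holomorphic functions on the tube $\operatorname{Re}x_i\in U+[0,L_i]$ that

* satisfy (6) for some $c_0$ and $b$, and
* vanish on $x_i=1$ whenever $i\notin I\cup J$.

With anticommuting symbols $\alpha_i,\beta_i$, form the complex
$$C=\bigoplus_{I,J} C^{I,J}\alpha_I\beta_J,\qquad\mathsf d=\sum_i\alpha_i(S_i-1)+\sum_i\beta_i(1-T_i).$$
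Let $\mathcal P_\epsilon$ be the space of entire $\mathbb Z^d$-periodic functions that satisfy (6) for some $c_0$ and $b$. Thus $\mathcal P_0=\mathbb C[z^{\pm1}]$.

**Lemma 3.** *The map $g\mapsto g\,\beta_1\cdots\beta_d$ induces an isomorphism*
$$\mathcal P_\epsilon\Big/\sum_i(T_i-1)\big((1-z_i)\mathcal P_\epsilon\big)\;\cong\;H^d(C).$$

*Proof.* We first construct a right inverse of $S-1$ in one variable. Let $F$ be holomorphic for $\operatorname{Re}x\in U+[0,L]$, with $|F|\le c_0e^{2\pi(b-2)|y|+\epsilon y^2}$ and $b$ a positive integer. Let $\chi$ be a smooth function of $\operatorname{Re}x$ that rises from $0$ to $1$ within a compact subinterval of $U$. Put
$$a(s)=-\operatorname{sgn}(\operatorname{Im}s)\big(b+\lfloor\epsilon|\operatorname{Im}s|/\pi\rfloor\big).$$
For $\operatorname{Re}x\in U+[0,L+1]$, define
$$G(x)=\sum_{m\ge1}(\chi F)(x-m)+\sum_{m\ge0}\big((\chi-1)F\big)(x+m)-2\mathrm i\iint\frac{e\big(a(s)(x-s)\big)}{e(x-s)-1}\,(F\bar\partial\chi)(s)\,dA(s).\tag{7}$$

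The sums are finite. To estimate the integral, put $\varphi(y)=2\pi b|y|+\epsilon y^2$ and $v=\operatorname{Im}s$. We have $|2\pi a(s)+\varphi'(v)|\le2\pi$. By convexity of $\varphi$,
$$\big|e\big(a(s)(x-s)\big)\big|\le e^{\varphi'(v)(y-v)+2\pi|y-v|}\le e^{\varphi(y)-\varphi(v)+2\pi|y|+2\pi|v|}.$$
The factor $1/(e(x-s)-1)$ is locally integrable, and bounded away from its poles. Hence
$$|G|\le Cc_0e^{2\pi(b+1)|y|+\epsilon y^2},$$
with $C$ independent of $\epsilon$.

The kernel in (7) is periodic in $x$ and has residue $1/\pi$ at each point of $s+\mathbb Z$. So the integral term cancels the $\bar\partial$-derivative $\sum_m(F\bar\partial\chi)(x+m)$ of the two sums. Thus $G$ is holomorphic, and $G(x+1)-G(x)=F(x)$. When required, we subtract $G(1)$ to obtain the vanishing condition.

Applied in the variable $x_i$, this right inverse commutes with $S_j$ for $j\ne i$ and preserves the vanishing conditions in the other variables. So for each $J$, the Koszul complex $C^{\bullet,J}$ of the operators $S_i-1$ is exact in positive degrees. Its kernel in degree $0$ is $\prod_{i\notin J}(1-z_i)\,\mathcal P_\epsilon$. The subcomplex of these kernels is therefore quasi-isomorphic to $C$. Its cohomology in degree $d$ is the stated quotient. ∎

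For a Laurent polynomial $f$, put $\Psi_f=\mathcal E(x)f(\tilde z)\in C^{[d],\emptyset}$. By (5), $\Psi_f\,\alpha_1\cdots\alpha_d$ is a cocycle. By Lemma 3 it is cohomologous to $g_f\,\beta_1\cdots\beta_d$ for some $g_f\in\mathcal P_\epsilon$.

The class of $g_f$ is canonical and is compatible with increasing $\epsilon$. It does not depend on $U$, because shrinking $U$ is a map of complexes that fixes $\mathcal P_\epsilon$, and any two admissible intervals lie in a third.

The proof of Lemma 3 produces a representative $g_f$ from $\Psi_f$ by a fixed finite expression in the $S_i$, the $T_i$ and the operators (7). Near any $(\omega_0,0)$ we can use the same $U$, $\chi$ and integers $b$. This representative has three properties.

* **(P1)** For bounded $\epsilon\ge\epsilon(\omega)$, it satisfies (6) with uniform $c_0$ and $b$.
* **(P2)** For fixed $\epsilon$, it is holomorphic in $u$. It is holomorphic in $(\omega,u)$ where $\epsilon(\omega)<\epsilon$.
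* **(P3)** For $\epsilon=\epsilon(\omega)$, its Fourier coefficients are continuous in $(\omega,u)$ at every point with $\omega$ real.

Property (P1) follows from the estimate for $G$. Property (P2) holds because (7) does not involve $(\omega,u)$. For (P3), note that $a(s)\to-b\operatorname{sgn}(\operatorname{Im}s)$ pointwise as $\epsilon\to0$, and apply dominated convergence at each step.

**Lemma 4.** *Let $\omega>0$ and $\epsilon=0$.*

1. *If $f\in\tilde{\mathcal N}$, then the class of $g_f$ is zero.*
2. *If $\omega$ is rational, then $\tilde Z[f]=Z[g_f]$.*

*Proof.* (1) Let $f_0$ be divisible by $1-\tilde z_i$. By (5), $\mathcal E$ continues holomorphically to the left in $x_i$, with bounds of the form (6). So $G=S_i^{-1}\Psi_{f_0}=\Psi_{\tilde T_if_0}$ is holomorphic on the tube of $C^{[d]\setminus\{i\},\emptyset}$. It vanishes on $x_i=1$ and is fixed by every $T_j$. Therefore
$$\mathsf d\big(G\,\alpha_{[d]\setminus\{i\}}\big)=\pm\Psi_{f_0-\tilde T_if_0}\,\alpha_1\cdots\alpha_d .$$

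(2) Write $\omega=\tilde N/N$ in lowest terms, so that $q$ and $\tilde q$ have orders $N$ and $\tilde N$. A point of the lattice $(N^{-1}\mathbb Z)^d$ can be written $x=k\omega-\tilde k$ with $k,\tilde k\in\mathbb Z^d$. Then $z=q^k$ and $\tilde z=\tilde q^{\tilde k}$. Regard $t(k)$ and $\tilde t(\tilde k)$ as functions of $x$. We claim that
$$\tilde t=\mathcal E\,t\quad\text{at all lattice points of }(-\omega,1)^d.\tag{8}$$

Both sides equal $1$ at $x=0$. The move $x\mapsto x+\omega\mathbf e_i$ fixes $\tilde t$ and multiplies $t$ by $r_i$, unless $x_i+\omega\in\mathbb Z$. The move $x\mapsto x-\mathbf e_i$ fixes $t$ and multiplies $\tilde t$ by $\tilde r_i$, unless $x_i-1\in\omega\mathbb Z$. Neither exception occurs for a move inside the box. For sufficiently small $u$ the multipliers are nonzero, so (5) propagates (8) along moves in both directions.

On $Nx_i\in\{-\tilde N,\dots,N-1\}$, the two moves form the rotation by $\tilde N$ modulo $N+\tilde N$. This is a single cycle, and it stays connected when the point $-\tilde N$ is removed. This proves (8) for sufficiently small $u$. The general case follows by analytic continuation in $u$.

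Now fix $c\in U$ and define a functional $\mathcal I$ on the degree $d$ part of $C$. On $F\gamma_1\cdots\gamma_d$ with each $\gamma_i\in\{\alpha_i,\beta_i\}$, let it be the sum of $Ft$ over the lattice points of $\prod_i[c,c+L_i)$. Let it vanish on all other components.

We show that $\mathcal I\circ\mathsf d=0$. The only components of degree $d-1$ that matter are those in which one index $i$ is absent and every other index occurs once. For such an $F$, put $\psi=Ft$ and suppress the other variables.

For $x_i\in[c,c+1)$ we have $(T_iF)t=\psi(x_i+\omega)$. Indeed, the only exceptional point has $x_i+\omega=1$, and $F$ vanishes there. So $\mathcal I(\mathsf dF)$ equals, up to sign,
$$\sum_{x_i\in[c,c+\omega)}\big(\psi(x_i+1)-\psi(x_i)\big)-\sum_{x_i\in[c,c+1)}\big(\psi(x_i+\omega)-\psi(x_i)\big).$$
This is zero, since the positive terms and the negative terms each run once over $[c,c+1+\omega)$.

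Finally, $\mathcal I(\Psi_f\,\alpha_1\cdots\alpha_d)=\tilde Z[f]$ by (8), while $\mathcal I(g_f\,\beta_1\cdots\beta_d)=Z[g_f]$. ∎

## 5. The modular transformation

For rational $\omega$, let $\mathbf Z(\omega,u)$ be the column vector $(Z[f_j])_j$ at $q=e(\omega)$, $X=e(u)$.

**Theorem 5.** *There are $\kappa>0$ and a matrix $W(\omega,u)$, meromorphic near $\{|\arg\omega|<\kappa\}\times\{0\}$, with the following property. For each $\omega_0>0$ there is a nonzero $D\in R$ such that*
$$\mathbf Z(-1/\omega,\,u/\omega)=W(\omega,u)\,\mathbf Z(\omega,u)\tag{9}$$
*whenever $(\omega,u)$ is near $(\omega_0,0)$, $\omega$ is rational and $D(q,X)\ne0$. For real $\omega$, the rows of $W$ are the vectors $\mu(g_{f_j})$.*

*Proof.* Suppose $g=\sum g_az^a$ satisfies (6). Cauchy's estimate gives
$$|g_a|\le c_0e^{-(2\pi|a|-b)^2/4\epsilon}\le c_0e^{-2|a|^2/\epsilon}\qquad(|a|>b/\pi).\tag{10}$$
For $\epsilon=0$ these coefficients vanish.

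*Off the real axis.* Suppose $|\operatorname{Im}u|<|\operatorname{Im}\omega|$ and $C_1\epsilon|\operatorname{Im}\omega|<1$. By (4) and (10), the series
$$D\mu(g)=\sum_ag_a\,D\mu(z^a)$$
converges absolutely for every $g\in\mathcal P_\epsilon$. It vanishes on each $(T_i-1)((1-z_i)\mathcal P_\epsilon)$, because it vanishes on $\mathcal N$ and the terms can be rearranged. So it depends only on the class of $g$.

We have $\epsilon(\omega)|\operatorname{Im}\omega|=C_0\sin^2(\arg\omega)$. Choose $\kappa<\pi/2$ with $C_0C_1\sin^2\kappa<1$. For $0<|\arg\omega|<\kappa$, define the rows of $DW$ to be $D\mu(g_{f_j})$. The result does not depend on the admissible $\epsilon$. Locally we may keep $\epsilon$ fixed, so $DW$ is holomorphic by (P2).

*At the real axis.* Work near $(\omega_0,0)$ with $\omega_0>0$, and now take $\epsilon=\epsilon(\omega)$. Let $c_0,b$ be as in (P1). Choose $D$ as in (3), with $A'\ge\max(A,b/\pi)$. The finite sum
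$$\sum_{|a|\le A'}(g_{f_j})_a\,D\mu(z^a)$$
is continuous at real points by (P3). By (4) and (10), the remaining terms contribute at most
$$c_0c_1\sum_{|a|>A'}\big(2+|\operatorname{Im}\omega|^{-1}\big)^{C_1|a|}e^{-|a|^2/\epsilon(\omega)}.$$
This tends to $0$ as $\operatorname{Im}\omega\to0$, because $\epsilon(\omega)=O(|\operatorname{Im}\omega|)$.

Thus $DW$ is holomorphic on the two opposite wedges $|\operatorname{Im}u|<\pm\operatorname{Im}\omega$ and extends continuously to their common real edge. The edge-of-the-wedge theorem [R] states that such a function extends holomorphically to a full neighbourhood of the edge.

For real $\omega$, the extension agrees with $D\mu(g_{f_j})$ for real $u$. By (P2) it also agrees for small complex $u$. Equation (9) now follows from Lemma 4(2) and (3). ∎

The *mirror datum* $(-B,-\sigma,n)$, with basis $f_j(z^{-1})$, has vector $\mathbf Z(-\omega,-u)$. Applying Theorem 5 to it gives the same statement for $\omega<0$, on the opposite sector.

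## 6. Proof of Theorem A

Here there is no parameter $X$. The invariant $Z$ is a $\mathbb C(q)$-linear combination of coordinates of finitely many vectors $N^s\mathbf Z$. Collect $Z$ and all these coordinates into a $1$-periodic vector $\mathbf Y$. The order of $\tilde q$ is $|\omega|N$, so Theorem 5 gives
$$\mathbf Y(-1/\omega)=W(\omega)\mathbf Y(\omega)\tag{11}$$
for rational $\omega$ outside a closed discrete subset of $\mathbb R\setminus\{0\}$. This new matrix $W$ is meromorphic on two sectors $|\arg(\pm\omega)|<\kappa$.

**The cocycle.** For $\omega_0\in\mathbb R$, consider germs at $\omega_0$ of functions on $\mathbb Q\setminus\{\omega_0\}$. Let $\mathcal V_{\omega_0}$ be the span of the coordinates of $\mathbf Y$ over the field of meromorphic germs.

Independent linear relations persist at nearby points. So the set on which $\dim\mathcal V_{\omega_0}$ is minimal is open. By periodicity and (11), the moves $\omega\mapsto\omega\pm1$ and $\omega\mapsto-1/\omega$ (for $\omega\ne0$) identify these spaces. Every orbit of the moves is dense. Hence the dimension is constant.

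At a root of unity $q$ of prime order, $Z\equiv1\pmod{1-q}$. So the germ of $Z$ at $0$ is nonzero. Choose coordinates $\mathbf J$ of $\mathbf Y$, beginning with $Z$, that form a basis of $\mathcal V_0$. The set where they span is open, and so is the set where they are dependent. These two sets are complementary, so $\mathbf J$ is a basis everywhere.

If $\gamma\omega_0\ne\infty$, then the germ of $\gamma$ at $\omega_0$ is a composite of moves. This is clear for irrational $\omega_0$. For rational $\omega_0$, Euclid's algorithm reduces us to $\omega_0=\gamma\omega_0=0$, where $\gamma$ acts as a power of $\omega\mapsto1-1/(\omega+1)$.

So $\mathbf J\circ\gamma$ is also a basis of $\mathcal V_{\omega_0}$. Hence $\mathbf J\circ\gamma=\Omega_\gamma\mathbf J$ for a unique invertible meromorphic germ $\Omega_\gamma$. By uniqueness, these germs glue and form a cocycle.

**Extension to a sector.** Let $\Omega$ be the cocycle matrix of $\omega\mapsto-1/\omega$, restricted to $\omega>0$. Write $\mathbf Y=G\mathbf J$ and $\mathbf J=\Pi\mathbf Y$, where $\Pi$ is a constant projection. By uniqueness, $G$ is periodic and meromorphic on a horizontal strip, $\Pi G=1$, and
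$$G(\omega)\,\Omega(\omega)^{-1}=W(-1/\omega)\,G(-1/\omega).\tag{12}$$
The right side is meromorphic for large $\omega$ with $|\arg\omega|<\kappa$. Applying $\Pi$ shows that $\Omega$ is meromorphic there, and then so is $G$. By periodicity, $G$ is meromorphic on $\mathbb C$. Now (12) shows that $\Omega$ is meromorphic on the whole sector.

**Extension to the cut plane.** The cocycle relation gives
$$\Omega(\omega)=\Omega\Big(\frac\omega{\omega+1}\Big)\,\Omega(\omega+1).$$
Iterating $n$ times writes $\Omega(\omega)$ as an ordered product of matrices $\Omega(\gamma\omega)$. Here $\gamma$ runs over the words of length $n$ in $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. For such a word, either $\gamma\omega=\omega+n$, or $c\geq1$ and
$$\gamma\omega=\frac ac\Big(1-\frac1{a(c\omega+d)}\Big).$$
On a compact subset of $\mathbb C\setminus(-\infty,0]$, the quantity $|c\omega+d|$ is at least a constant times $c+d$. Also $a(c+d)\to\infty$ uniformly as $n\to\infty$. So for large $n$ all the points $\gamma\omega$ lie in the sector. This continues $\Omega$ to $\mathbb C\setminus(-\infty,0]$.

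For a general $\gamma$ with $c>0$, put $m=\lceil d/c\rceil$. Then $\gamma\omega=\gamma'(-1/(\omega+m))$, where $\gamma'$ has bottom row $(mc-d,\,c)$ and $0\le mc-d<c$. The map $\omega\mapsto\omega+m$ sends the cut plane of $\gamma$ into $\mathbb C\setminus(-\infty,0]$. The map $\omega\mapsto-1/(\omega+m)$ sends it into the cut plane of $\gamma'$. Induction on $c$ gives the extension. The case $c<0$ follows by mirror symmetry. ∎

## 7. Proof of Theorem B

Let $\mathbb K$ be the field of meromorphic germs at $(\theta,u)=(0,0)$. We evaluate its elements at $(\theta,u)=(1/\tau,\lambda/\tau)$. The shift $\tau\mapsto\tau+1$ is the automorphism $(\theta,u)\mapsto(\theta,u)/(1+\theta)$.

Expanding numerator and denominator into homogeneous parts, each nonzero $a\in\mathbb K$ takes the form
$$a=\tau^{\deg a}\big(a^0(\lambda)+O(1/\tau)\big),$$
with $a^0$ a nonzero rational function. For $\lambda$ outside a finite set, the bracket is holomorphic in $(\lambda,1/\tau)$ near $1/\tau=0$.

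**Proposition 6.** *Let $Z_N$ be a $\mathbb K$-linear combination of state sums, evaluated at $\tau=N$, $q=e(1/N)$, $X=e(\lambda/N)$. There are $a_0,\dots,a_m\in\mathbb K$ of degree at most $0$, with $a_0=a_m=1$, whose limits at $\tau=\infty$ do not depend on $\lambda$. For each $\lambda$ outside a finite set they satisfy*
$$\sum_ja_jZ_{N+j}=0\qquad\text{for all large }N.$$

*Proof.* Let $\mathbf Y(\tau)$ be the concatenation of the vectors $\mathbf Z(1/\tau,\lambda/\tau)$ for the data involved. Take $\omega=1+1/\tau$ in (9). Then $-1/\omega\equiv1/(\tau+1)\pmod 1$ and $u/\omega=\lambda/(\tau+1)$. Hence
$$\mathbf Y(\tau+1)=V(\tau)\mathbf Y(\tau),$$
where $V$ is block diagonal with entries in $\mathbb K$. For $\lambda$ outside a finite set, this holds for all integers $\tau$ of large modulus and of either sign.

*Step 1: growth.* We show that there are $\delta,C>0$, independent of $\lambda\in\mathbb C\setminus\mathbb Q$, such that
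$$\|V(\tau+n-1)\cdots V(\tau)\|\le e^{C\tau}\qquad\big(n\le\delta\tau,\ \tau\ge\tau_0(\lambda)\text{ real}\big).\tag{13}$$

It suffices to treat one block, and by continuity we may omit countably many $\tau$. Since $\lambda\notin\mathbb Q$, we may therefore assume that no nonzero element of $R$ vanishes at any of the levels $\tau+j$. By Lemma 4(1), $V$ is then the matrix of the map $f\mapsto g_f$ between the specialisations of $\mathcal H$ at consecutive levels. So the rows of the product are found by applying this map $n$ times to the $f_j$, and applying $\mu$ only at the end.

Let $|a|\le\tau$. Then
$$z^{-a}\Psi_{z^a}=\mathcal E(x)\,e\big(-a\cdot x/(\tau+1)\big)$$
satisfies (6) with $\epsilon=0$ and uniform constants. Conjugation by $z^a$ only multiplies $T_i$ by the number $q^{a_i}$, of modulus $1$. So the construction of §4 gives a representative $g_{z^a}=z^ag$, where $g$ is a Laurent polynomial of bounded degree and bounded $\ell^1$-norm. After $n\le\delta\tau$ steps, with $\delta$ small, we obtain a Laurent polynomial of degree $O(n+1)$ and $\ell^1$-norm $e^{O(n)}$.

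It remains to bound $\mu(z^a)$ for its exponents $a$. For small $\delta$, the factors of $\Delta_a$ in Lemma 2 have $j\le\tau/8$. Once $|a|$ exceeds a constant $A(\lambda)$, they satisfy
$$\big|1\pm e\big((j+l\lambda)/\tau\big)\big|\ge c|a|/\tau,$$
with $c>0$ independent of $\lambda$. Each reduction step thus costs at most $(C'\tau/|a|)^{C'}$ and lowers $|a|$ by at least $\eta$. For $|a|\le A(\lambda)$, the vector $\mu(z^a)$ is meromorphic in $1/\tau$. Therefore
$$|\mu(z^a)|\le\tau^{O_\lambda(1)}\max_k\Big(\frac{(C''\tau)^k}{k!}\Big)^{C'}\le\tau^{O_\lambda(1)}e^{C'C''\tau}.$$
This proves (13).

*Step 2: a forward recursion.* Write $Z_N=v_0\mathbf Y(N)$ with a row vector $v_0$ over $\mathbb K$, which we may assume is nonzero. Put $v_{j+1}(\tau)=v_j(\tau+1)V(\tau)$, so that $Z_{N+j}=v_j\mathbf Y(N)$. Let
$$v_m+\sum_{j<m}a_jv_j=0$$
be the first linear dependence, and let $\mathsf A$ be its companion matrix. The matrix $\mathsf B$ with rows $v_0,\dots,v_{m-1}$ has a right inverse over $\mathbb K$, and $\mathsf B(\tau+1)V(\tau)=\mathsf A(\tau)\mathsf B(\tau)$. So $\mathsf A$ also satisfies (13), with $C+1$ in place of $C$, for all but finitely many $\lambda\notin\mathbb Q$.

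Put $s=\max\big(0,\max_j\deg a_j/(m-j)\big)$. The gauge transformation $\operatorname{diag}(\tau^{js})$ turns $\mathsf A$ into $\tau^s(\mathsf A_0(\lambda)+o(1))$, with $\mathsf A_0$ a companion matrix. Let $\rho(\lambda)$ be its spectral radius.

If $\rho>0$, any product of $n$ matrices close enough to $\mathsf A_0$ has norm at least a constant times $(\rho/2)^n$. Indeed, in adapted norms these matrices preserve a cone around the sum of the generalised eigenspaces of modulus $\rho$, and on that cone they multiply the norm of this component by at least $\rho/2$.

Taking $n=\lfloor\delta\tau\rfloor$ gives
$$(\tau^s\rho/2)^{\lfloor\delta\tau\rfloor}\le e^{(C+2)\tau}\qquad\text{for large }\tau.$$
If $s>0$, then $\rho>0$ for generic $\lambda$, and this inequality fails. So $s=0$, and $\rho$ is bounded independently of generic $\lambda$. The limits of the $a_j$ are then bounded rational functions of $\lambda$. They are therefore constant.

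*Step 3: a backward recursion.* The recursion of Step 2 also holds at large negative integers $\tau$. Apply it to the mirror data with the row vector $v_0(-\theta,-u)$. The resulting sequence has the value $Z_N$ at $\tau=-N$. We obtain a second recursion for $Z_N$ with the same properties, now with lowest coefficient $1$. Shift the forward recursion until the two involve disjoint ranges of indices, with the forward one on top, and add them. ∎

By Lemma 1 and §2(a), Proposition 6 applies to the Kashaev invariant and to the unnormalised WRT sum. The ratio of the normalising factors at levels $N+1$ and $N$ is holomorphic and nonzero at $N=\infty$. This proves the recursion in Theorem B.

For the continuation we use a standard fact.

**(V)** *Let $p\not\equiv0$, $g$ and $k$ be entire, with $p(\zeta_0)\ne0$. A germ $\psi$ at $\zeta_0$ that satisfies*
$$p(\zeta)\psi(\zeta)+\int_{\zeta_0}^\zeta k(\zeta,\xi)\psi(\xi)\,d\xi=g(\zeta)$$
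*continues along every path that avoids the zeros of $p$.*

Indeed, the Picard iterates are holomorphic on the universal cover of $\{p\ne0\}$, and their successive differences are locally $O(C^n/n!)$.

Rewrite the recursion as $\sum_jb_j(1/(N+j))Z_{N+j}=0$, with $b_j$ holomorphic at $0$. There are entire functions $\hat b_j$ of exponential type such that
$$b_j(1/n)=a_j(0)+\int_0^\infty\hat b_j(s)e^{-ns}ds\qquad(n\geq N_0),$$
where we take $N_0$ large and greater than these types. The recursion gives $Z_N=O(C^N)$. So $L(\zeta)=\sum_{n\ge N_0}Z_ne^{-n\zeta}$ converges in a right half-plane. There,
$$\sum_je^{j\zeta}\Big(a_j(0)L(\zeta)+\int_\zeta^{+\infty}\hat b_j(\xi-\zeta)L(\xi)\,d\xi\Big)$$
is a Laurent polynomial in $e^\zeta$. Split the integral at a fixed $\zeta_0$. The part from $\zeta_0$ to $+\infty$ is entire in $\zeta$, so (V) applies. In the variable $z=e^{-\zeta}$, the only possible singularities are $0$ and the zeros of $\sum_ja_j(0)z^{-j}$. ∎

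## 8. Proofs of Theorem C and Corollary D

Write $\Phi=\sum_nc_n(h)$. Here $c_n$ is the $n$th term of (1), or the sum of the terms in §2(c) with $\max k_i=n$. Each $c_n$ is entire and vanishes to order at least $n$ at $h=0$.

**Estimates.** We argue as in [GL1]. By §2, $c_n$ is a sum of $(n+1)^{O(1)}$ terms of the shape (2), with $\ell_j=O(n+1)$ and $G=O((n+1)^2)$. Take $|h|=\delta/(n+1)$ with $\delta$ small. Then $|1-q^j|\asymp j/(n+1)$ for all relevant $j$. So each factor $(q;q)_{\ell_j}^{\pm1}$ is at most $e^{O(n+1)}$, as is every other factor. By the Schwarz lemma,
$$|c_n(h)|\le C^{n+1}\big((n+1)|h|\big)^n\qquad\big(|h|\le\delta/(n+1)\big),\tag{14}$$
locally uniformly in $\lambda$. Cauchy's estimate then bounds the coefficient of $h^k$ in $\Phi$ by $C^{k+1}k!$, after enlarging $C$. So $\widehat\Phi$ converges near $0$, locally uniformly in $\lambda$.

**A difference equation.** Let $|\lambda|\le1$ and fix a large integer $p$. Put
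$$F_N=\sum_{p(n+1)\le N}c_n(-2\pi\mathrm i/N).$$
By (14), a term with $n\ge k$ is at most $C\big(2\pi C(n+1)/N\big)^k2^{k-n}$. These terms add up to $O(N^{-k})$. Hence $F_N$ is asymptotic to the formal series $\phi(N)$, where $\phi(\tau)=\Phi(-2\pi\mathrm i/\tau)$.

For large $p$, all arguments $\ell_j$ in $F_N$ are less than $N$. So Lemma 1 and Proposition 6 apply to $F_N$. Expanding its recursion asymptotically gives
$$\sum_{j=0}^ma_j\,\phi(\tau+j)=0.\tag{15}$$
Each coefficient of (15) is rational in $\lambda$. So (15) holds for all $\lambda\in\mathbb C$ outside a finite set.

**The Borel plane.** Let $\psi$ and $\hat a_j$ be the Borel transforms of $\phi$ and $a_j$ with respect to $1/\tau$. The $\hat a_j$ are entire of exponential type, because the $a_j$ converge. Put $P(y)=\sum_j\big(\lim_{\tau\to\infty}a_j\big)y^j$. This polynomial does not depend on $\lambda$, and its extreme coefficients equal $1$. Equation (15) becomes
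$$P(e^{-\zeta})\psi(\zeta)+\sum_j\int_0^\zeta\hat a_j(\zeta-\xi)e^{-j\xi}\psi(\xi)\,d\xi=-\sum_j\hat a_j(\zeta).$$
Split the integral at a small base point and apply (V). Then $\psi$ continues along every path that avoids the zeros of $P(e^{-\zeta})$. These zeros form finitely many cosets of $2\pi\mathrm i\mathbb Z$.

Since both extreme coefficients of $P$ are nonzero, the functions $e^{-j\zeta}/P(e^{-\zeta})$ for $0\le j\le m$ are bounded at distance at least $\eta$ from the zeros. Also $|e^{-j\xi}|\le|e^{-j\zeta}|e^{m|\zeta-\xi|}$. Along a path $\zeta(s)$ at this distance, parametrised by arc length, we obtain
$$|\psi(\zeta(s))|\le Ce^{Cs}+C\int_0^se^{C(s-s')}|\psi(\zeta(s'))|\,ds'.$$
Gronwall's inequality gives $|\psi(\zeta(s))|\le Ce^{2Cs}$.

These bounds are uniform on any circle $|\lambda'|=R_0$ that avoids the finite exceptional set. For $|\lambda|<R_0$, the integral
$$\frac1{2\pi\mathrm i}\oint_{|\lambda'|=R_0}\frac{\psi(\lambda',\zeta)}{\lambda'-\lambda}\,d\lambda'$$
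equals $\psi(\lambda,\zeta)$ for small $\zeta$. It therefore gives the continuation, its holomorphy in $\lambda$ and its bound for all $\lambda$, including the exceptional values.

The Borel variable dual to $h$ is $-2\pi\mathrm i\zeta$. This turns cosets of $2\pi\mathrm i\mathbb Z$ into cosets of $4\pi^2\mathbb Z$, and proves Theorem C. ∎

**Proof of Corollary D.** Let $\Gamma_\pm$ run straight from $0$ to $\eta(1\pm\mathrm i)$, and then horizontally to $+\infty$. The set $\Sigma$ lies on finitely many horizontal lines. So for small $\eta$, the integral
$$s_\pm\Phi=1+\int_{\Gamma_\pm}e^{-\xi/h}\,\widehat\Phi(\xi)\,d\xi$$
does not depend on $\eta$. By Theorem C it converges and is holomorphic on the stated domain. Watson's lemma gives the uniform asymptotic expansion.

At $\lambda=n\in\mathbb Z_{>0}$, the series $\Phi_K$ converges to $J_{K,n}(e^{-h})$. Its Borel sum therefore has this value.

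A recursion for $J_{K,n}$ holds for $\Phi_K(\lambda,h)$, because each coefficient in $h$ is a polynomial in $\lambda$ that vanishes at all large integers. Borel summation commutes with multiplication by convergent series. So the recursion holds for $s_\pm\Phi_K$. ∎

## References

[AM] J. E. Andersen, W. E. Mistegård, *Resurgence analysis of quantum invariants of Seifert fibered homology spheres*, J. London Math. Soc. 105 (2022).

[BD] S. Bettin, S. Drappeau, *Modularity and value distribution of quantum invariants of hyperbolic knots*, Math. Ann. 382 (2022).

[BS] R. Bieri, R. Strebel, *Valuations and finitely presented metabelian groups*, Proc. London Math. Soc. 41 (1980).

[CG] O. Costin, S. Garoufalidis, *Resurgence of the Kontsevich–Zagier power series*, arXiv:math/0609619.

[ES] J. Écalle, S. Sharma, *Power series with sum-product Taylor coefficients and their resurgence algebra* (2011).

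[Fa] L. D. Faddeev, *Discrete Heisenberg–Weyl group and modular group*, Lett. Math. Phys. 34 (1995).

[Fang] H. Fang, *Spectral summation and critical asymptotics of Newton knot invariants*, arXiv:2611.31827.

[FW] V. Fantini, C. Wheeler, *Summability for state integrals of hyperbolic knots*, arXiv:2410.20973.

[G] S. Garoufalidis, *Chern–Simons theory, analytic continuation and arithmetic*, arXiv:0711.1716.

[GGMW] S. Garoufalidis, J. Gu, M. Mariño, C. Wheeler, *Resurgence of Chern–Simons theory at the trivial flat connection*, Comm. Math. Phys. 406 (2025).

[GK] S. Garoufalidis, R. Kashaev, *Evaluation of state integrals at rational points*, Commun. Number Theory Phys. 9 (2015).

[GL1] S. Garoufalidis, T. T. Q. Lê, *Gevrey series in quantum topology*, J. Reine Angew. Math. 618 (2008).

[GL2] S. Garoufalidis, T. T. Q. Lê, *Asymptotics of the colored Jones function of a knot*, Geom. Topol. 15 (2011).

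[GRW] S. Garoufalidis, D. Radchenko, C. Wheeler, *Real quadratic fields and finite quantum dilogarithms II: traces of quantum modular cocycles*, arXiv:2611.12257.

[GW] S. Garoufalidis, C. Wheeler, *Modular $q$-holonomic modules*, arXiv:2203.17029.

[GZ] S. Garoufalidis, D. Zagier, *Knots, perturbative series and quantum modularity*, SIGMA 20 (2024).

[H] K. Habiro, *A unified Witten–Reshetikhin–Turaev invariant for integral homology spheres*, Invent. Math. 171 (2008).

[KM] R. Kirby, P. Melvin, *The 3-manifold invariants of Witten and Reshetikhin–Turaev for $sl(2,\mathbb C)$*, Invent. Math. 105 (1991).

[KMM] R. Kashaev, V. Mangazeev, M. Mariño, *Analytic quantum invariants*, arXiv:2610.24247.

[LZ] J. Lewis, D. Zagier, *Period functions for Maass wave forms. I*, Ann. of Math. 153 (2001).

[Mu] Y. Murakami, *A framework for proving quantum modularity: Application to Witten's asymptotic expansion conjecture*, preprint (2025).

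[R] W. Rudin, *Lectures on the Edge-of-the-Wedge Theorem*, CBMS Regional Conference Series 6 (1971).

[W] C. Wheeler, *Quantum modularity for a closed hyperbolic 3-manifold*, SIGMA 21 (2025).

[Z] D. Zagier, *Quantum modular forms*, Clay Math. Proc. 11 (2010).
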